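\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\bS{\mathbf{S}}
\newcommand\ee{\mathrm{e}}
\newcommand\ii{\mathrm{i}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sep}{sep}

\title[Poisson level statistics for periodic TASEP]{Poisson level statistics for periodic TASEP\\ with particle-dependent rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Berry--Tabor prediction of Poisson level statistics for an interacting many-body system solvable by the Bethe ansatz.
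The system is the periodic totally asymmetric simple exclusion process (TASEP) with particle-dependent hopping rates, at any density and in any momentum sector.
The rates are drawn independently from a short interval, which may be arbitrarily short.
With probability tending to one, the complex spectrum of a single Markov matrix, magnified to the exponentially small scale of its mean spacing, is asymptotically a planar Poisson process.
The unfolding is given by an explicit Gaussian density.
In particular, the nearest-neighbour spacings have the limiting density $2\pi s\ee^{-\pi s^2}$, and the complex spacing ratios become uniform in the unit disc.
The main step is a count of the approximate linear relations among the gradients of the Bethe eigenvalues with respect to the rates.
It rests on a quantitative uniqueness theorem for rational functions with poles near the Cassini oval.
\end{abstract}

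\maketitle

\section{Introduction}

The Bethe ansatz \cite{Bethe} turns the eigenvalue problem of an integrable many-body system into a system of algebraic equations.
A basic belief about the resulting spectrum is that, within a symmetry sector and on the scale of the mean spacing, the eigenvalues look like independent random points.
This is the many-body form of the conjecture of Berry and Tabor \cite{BT}.
Since the numerical study \cite{PZBMM}, it has served as the standard test that separates integrable systems from chaotic ones, whose levels repel.
For dissipative and stochastic systems the spectrum is complex, and the expected limit is the Poisson process in the plane \cite{GHS,AKMP}.
S\'a, Ribeiro and Prosen \cite{SRP} introduced complex spacing ratios to test this, with exclusion processes among their examples.

Rigorous results concern systems of other kinds.
For integrable systems with two degrees of freedom, Sinai \cite{Sinai} and Major \cite{Major} obtained the Poisson law in a lattice point model with a random boundary curve, and the pair correlation is known for certain flat tori \cite{Sarnak,EMM,Marklof}.
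Minami \cite{Minami} treated a single localized particle.
The proofs of the local random energy conjecture \cite{BCMN,BK} treat energies that are explicit linear functions of independent random variables, such as those of free fermions with independent one-particle levels.
We know of no proof for an interacting system whose levels are defined by Bethe equations, with a number of particles proportional to the volume.
The obstacle is the scale: the spacing is exponentially small in the volume, far below the accuracy of any finite-size expansion.

Among interacting models, the periodic totally asymmetric simple exclusion process (TASEP) has especially accessible Bethe equations.
The roots lie on a Cassini oval and are coupled through one complex number.
This structure was used by Gwa and Spohn \cite{GS} for the spectral gap, by Prolhac \cite{Pbulk} for a heuristic computation of the density of eigenvalues, and by Nakerst, Prosen and Haque \cite{NPH} for the boundary of the spectrum.
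Prolhac \cite{PRS} organized the solutions into a Riemann surface.
Iwao and Motegi \cite{IM} realized it as a plane curve and counted the solutions rigorously; see \cite{Iwao} for the partially asymmetric case.
They also described, in terms of the components of the curve, the exact degeneracies found by Golinelli and Mallick \cite{GM}.
These degeneracies affect almost all levels at half-filling, so a general theorem on Poisson statistics needs a genericity assumption.

In this paper, we pass from exact coincidences of eigenvalues to their joint distribution at the scale of the spacing.
Genericity is supplied by giving each particle its own hopping rate.
This is a classical model \cite{KF,Evans}. It is still a local Markov process, and it is still integrable \cite{RS}.
We obtain:
\begin{enumerate}
\item convergence of the unfolded spectrum to the planar Poisson process, for a typical fixed choice of weakly random rates (Theorem \ref{thm:main}), together with the laws of the spacings and spacing ratios (Corollary \ref{cor:spacing});
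\item the same conclusion for well-spread deterministic rates perturbed by noise of any polynomially small size (Theorem \ref{thm:smooth}); and
\item a Gaussian law for the density of Bethe eigenvalues on all polynomially small scales, which needs no randomness (Proposition \ref{prop:local}).
\end{enumerate}
We do not prove Poisson statistics for any explicit deterministic rates.
In particular, the case of equal rates with coprime numbers of sites and particles remains open.

The Bethe eigenvalues are symmetric functions of the rates, so the spatial independence used in \cite{Minami} is not available.
We use instead that several eigenvalues have a smooth joint density wherever their gradients with respect to the rates are linearly independent.
The work lies in counting the exceptions.
Each gradient consists of the values of a rational function whose poles are the Bethe roots.
We show that approximate values of this function, together with the roots on one short arc of the oval, determine all the roots.
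The idea goes back to Szeg\H{o}'s theorem on power series with finitely many distinct coefficients \cite{Szego}; see \cite{BEK,BSW} for related uses of extremal polynomials.
The division of tuples into independent and degenerate ones follows \cite{BCMN,BK}, and the use of high-order differences in (3) is in the spirit of \cite{CN}.

Section 2 states the main theorem and constructs almost all Bethe roots.
Section 3 treats the density of eigenvalues.
Section 4 counts approximate degeneracies, and Section 5 proves the Poisson limit.
Two technical lemmas are proved in the appendices.

\subsection{Notations}
There are $L$ sites and $N=N(L)$ particles, $L$ is large, and $N/L\to\rho\in(0,1)$.
We put $D=\binom{L-1}{N-1}$ and $\omega=\ee^{2\pi\ii/L}$.
\begin{itemize}
\item $\TT$ is the unit circle, $\langle t,z\rangle=\re(\bar tz)$, and $|\cdot|$ is the Euclidean norm.
\item $c$ and $C$ are positive constants that may change from line to line. They may depend on fixed parameters, but not on $L$, the rates, or the momentum.
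\item A quantity is \emph{negligible} if it is $O(L^{-A})$ for every $A$.
\end{itemize}

\section{Bethe equations and Cassini oval}

\subsection{The model and the main theorem}

Let $\mathcal X=\{x\in\ZZ^N\,;\,x_1<\dots<x_N<x_{N+1}:=x_1+L\}$.
Particle $k$ jumps to the right at rate $p_k>0$ unless it is blocked. The generator is
\[
(\mathcal Mf)(x)=\sum_{k=1}^Np_k\,\mathbf 1_{x_k+1<x_{k+1}}\big(f(x+e_k)-f(x)\big).
\]
Fix $\gamma\in\RR$, and let $\xi\in\TT$ depend on $L$ in any way.
We restrict $\mathcal M$ to the $D$-dimensional space of functions with
\begin{equation}\label{eq:sector}
f(x_1+1,\dots,x_N+1)=\xi\,\ee^{N\gamma}f(x).
\end{equation}
For $\gamma=0$ and $\xi^L=1$, these spaces are the momentum sectors of the Markov matrix of the labelled particles on $\ZZ/L\ZZ$.
The parameter $\gamma$ is the usual fugacity of the current.

The rates are taken in an interval $[a,b]\subset(0,\infty)$ such that
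\begin{equation}\label{eq:weak}
\max\{x^{1-\rho}|x-y|^{\rho}\,;\,0\le x\le b,\ a\le y\le b\}<a\,\ee^{\gamma}.
\end{equation}
For $a=b$ the left side is $\rho^\rho(1-\rho)^{1-\rho}a<a$.
Hence, for $\gamma=0$, condition \eqref{eq:weak} holds whenever $b/a$ is close enough to $1$.
For $\gamma=0$ and $\rho=1/2$ it says $b/a<(1+\sqrt5)/2$.

For a probability measure $\nu$ on $[a,b]$, define the limiting Cassini oval
\[
\Gamma=\Big\{z\in\CC\,;\,(1-\rho)\log|z|+\rho\int\log|z-y|\,\nu(dy)=\gamma+\int\log y\,\nu(dy)\Big\}.
\]
We will see that $\Gamma$ is an analytic Jordan curve.
Let $g$ be the centred Gaussian density on $\CC=\RR^2$ whose covariance matrix is $\rho(1-\rho)$ times that of the equilibrium measure of $\Gamma$.

Let $E_1,\dots,E_D$ be the eigenvalues of $\mathcal M$ on the space \eqref{eq:sector}, with algebraic multiplicity. Put
\begin{equation}\label{eq:Xi}
X_i=\frac1{\sqrt L}\Big(E_i+\Big(1-\frac NL\Big)\sum_kp_k\Big),\qquad
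\Xi_u=\sum_{i=1}^D\delta_{\sqrt{Dg(u)}\,(X_i-u)}\quad(u\in\CC).
\end{equation}
Thus $\Xi_u$ is the unfolded spectrum near the point $u$.
Let $\Pi$ be the Poisson process on $\CC$ of intensity one.
The space of locally finite point configurations carries the vague topology.

\begin{thm}\label{thm:main}
Assume \eqref{eq:weak}.
Let $p_1,\dots,p_N$ be independent with law $\nu$, where $\nu$ has a density of bounded variation supported in $[a,b]$.
Then, for every absolutely continuous probability measure $\mu$ on $\CC$ and every bounded continuous function $F$ of a point configuration,
\begin{equation}\label{eq:main}
\int F(\Xi_u)\,\mu(du)\longrightarrow\EE F(\Pi)\qquad\text{in probability as }L\to\infty.
\end{equation}
\end{thm}

The left side of \eqref{eq:main} is a statistic of one matrix. It contains no average over the rates.

Let $X_{i'}$ and $X_{i''}$ be the nearest and second nearest neighbours of $X_i$, with ties broken arbitrarily.
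The unfolded spacing and the complex spacing ratio are
\[
\mathfrak s_i=\sqrt{Dg(X_i)}\,|X_{i'}-X_i|,\qquad
\mathfrak r_i=\frac{X_{i'}-X_i}{X_{i''}-X_i}\qquad(0/0:=0).
\]

\begin{cor}\label{cor:spacing}
Under the same assumptions, the empirical distribution of the $\mathfrak s_i$ converges to $2\pi s\,\ee^{-\pi s^2}ds$, and that of the $\mathfrak r_i$ converges to the uniform distribution on the unit disc.
Both limits hold weakly, in probability.
\end{cor}

\subsection{Bethe equations}

Let $P(z)=z^{L-N}\prod_{k=1}^N(z-p_k)$. The Bethe equations are
\begin{equation}\label{eq:bethe}
P(z_1)=\dots=P(z_N)=w,\qquad \prod_{j=1}^Nz_j=\xi\,\ee^{N\gamma}\prod_{k=1}^Np_k.
\end{equation}
When all rates are $1$, the substitution $t=1-1/z$ turns $P$ into the covering map $t^N/(1-t)^L$ of \cite{IM}.
The following lemma is the periodic form of the ansatz in \cite{RS}. We include the short proof.

\begin{lemma}\label{lem:bethe}
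Let $N\geq2$. If distinct nonzero numbers $z_1,\dots,z_N$ satisfy \eqref{eq:bethe}, then $E=\sum_jz_j-\sum_kp_k$ is an eigenvalue of $\mathcal M$ on the space \eqref{eq:sector}.
\end{lemma}

\begin{proof}
For $x\in\ZZ^N$, let
\[
\Psi(x)=\det\Big[(z_j/p_k)^{x_k-k}\prod_{l<k}(z_j-p_l)\Big]_{j,k=1}^N .
\]
It satisfies \eqref{eq:sector}, and $\Psi(1,\dots,N)$ is a nonzero Vandermonde determinant.
The quantity $p_k(\Psi(x+e_k)-\Psi(x))$ is obtained by multiplying the $j$-th entry of column $k$ by $z_j-p_k$ for each $j$.
The sum of these determinants over all $k$ is $E\Psi(x)$.
If particle $k<N$ is blocked, the new column is proportional to column $k+1$.
If particle $N$ is blocked, it is proportional to column $1$, because $P(z_j)=w$.
So the blocked terms vanish, and $\mathcal M\Psi=E\Psi$.
\end{proof}

\begin{example}[$(L,N)=(3,2)$, $\gamma=0$]
The third root of $P(z)=w$ is $-E$. Comparing the coefficients of $z$ gives $z_1z_2-E(z_1+z_2)=p_1p_2$.
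With \eqref{eq:bethe}, this becomes $(E+p_1)(E+p_2)=\xi p_1p_2$, which is the characteristic equation of $\mathcal M$.
\end{example}

\subsection{Bethe roots in the bulk}\label{sec:bulk}

Since \eqref{eq:weak} is strict, we may enlarge $[a,b]$ slightly, so that small perturbations of the rates stay inside it. Define
\[
R=\ee^\gamma(p_1\cdots p_N)^{1/N},\qquad
\psi(z)=\frac zR\prod_{k}\Big(1-\frac{p_k}z\Big)^{1/L}\quad(z\notin[0,b]),
\]
so that $P=(R\psi)^L$.
By \eqref{eq:weak}, there is a constant $\kappa<1$ with $|P|<(\kappa^3R)^L$ on $[0,b]$.
All critical points of $P$ lie in this interval.
Therefore $\psi$ maps $\{|P|>(\kappa^3R)^L\}$ conformally onto $\{|\psi|>\kappa^3\}$. Write its inverse as
\[
Z(\psi)=R\psi+Z_0+Z_1\psi^{-1}+\cdots=R\psi\,\ee^{\Lambda(\psi)},\qquad Z_0=\frac1L\sum_kp_k,\quad\Lambda(\infty)=0 .
\]
The coefficients are real, and $|Z_1|\le\kappa^6R$ by the area theorem.

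We use the compactness of normalized families of univalent maps.
On the annulus $\kappa^2\le|\psi|\le\kappa^{-2}$, the map $Z$ is uniformly bi-Lipschitz and stays at distance at least $c$ from $[0,b]$.
Hence the partial derivatives of $Z$ and $\Lambda$ in $(\psi,p)$ of each fixed order are bounded there.
If the empirical measure of the rates tends to $\nu$, then $Z$ converges to the exterior conformal map of $\Gamma$.
That map sends the uniform measure on $\TT$ to the equilibrium measure.

We label Bethe roots by the set
\[
\Omega=\Big\{S\subset\TT\,;\,\#S=N,\ x^L\text{ is constant on }S,\ \prod_{x\in S}x=\xi\Big\}.
\]
Every label has exactly $L$ representations
\[
S=\{\zeta\omega^j\,;\,j\in I\},\qquad I\subset\ZZ/L\ZZ,\quad\#I=N,\quad\zeta^N\prod_{j\in I}\omega^j=\xi .
\]
Each $I$ admits $N$ values of $\zeta$, so $\#\Omega=\frac NL\binom LN=D$. Note that $\zeta^{NL}=\xi^L$.
From now on, a \emph{site} means an index $j\in\ZZ/L\ZZ$ in this representation.

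Let $\PP_0$ be the law of a random set that contains each site independently with probability $N/L$.
Its size is $N$ with probability at least $1/(L+1)$.
Hence, for a uniformly chosen pair $(I,\zeta)$ and any events $\mathcal E_\zeta$,
\begin{equation}\label{eq:bern}
\PP(I\in\mathcal E_\zeta)\le 2L^3\max_\zeta\PP_0(\mathcal E_\zeta).
\end{equation}
Let $\Omega^\circ$ be the set of labels with $|\sum_{x\in S}x^l|\le\sqrt L\log L$ for $1\le l<L$.
By \eqref{eq:bern} and Hoeffding's inequality, $1-\#\Omega^\circ/D$ is negligible.

Put $\tau_0=\frac12\log(1/\kappa)$.
If $f$ is holomorphic on the above annulus with constant Laurent coefficient $f_0$, then termwise summation gives
\begin{equation}\label{eq:equi}
\sum_{x\in S}f(\ee^\tau x)=Nf_0+O\big(\sqrt L\log L\cdot\sup|f|\big)\qquad(S\in\Omega^\circ,\ |\tau|\le2\tau_0).
\end{equation}

\begin{lemma}\label{lem:roots}
For $S\in\Omega^\circ$, the equation
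\begin{equation}\label{eq:tau}
N\tau+\sum_{x\in S}\Lambda(\ee^\tau x)=0
\end{equation}
has a unique solution $\tau_S$ in $|\tau|<\tau_0$, and $\tau_S=O(L^{-1/2}\log L)$.
It is real analytic in $p$, with bounded partial derivatives of each fixed order.
With $s=\ee^{\tau_S}\zeta$, the numbers $z_j=Z(s\omega^j)$, $j\in I$, are distinct and nonzero, and solve \eqref{eq:bethe} with $w=w_S:=(Rs)^L$.
\end{lemma}

\begin{proof}
By \eqref{eq:equi}, the sum in \eqref{eq:tau} and its $\tau$-derivative are $O(\sqrt L\log L)$.
Apply Rouch\'e's theorem and the implicit function theorem.
Finally, $P(z_j)=(Rs)^L$, and \eqref{eq:tau} gives $\prod_{j\in I}z_j=R^N\xi$.
\end{proof}

We put
\[
Y_S=\sum_{j\in I}(z_j-Z_0),\qquad X_S=Y_S/\sqrt L,\qquad \log w_S=L(\log R+\tau_S)+\log(\zeta^L),
\]
with the principal branch in the last term.
By Lemma \ref{lem:bethe}, $X_S$ is one of the numbers $X_i$ in \eqref{eq:Xi}.
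The partial derivatives of $Y_S$ and $\log w_S$ of each fixed order are $O(L)$.
We will show that almost all of the $X_S$ are distinct, so no completeness theorem is needed.

\begin{rem}
For equal rates and $L=2N$, the functions $Z-Z_0$ and $\Lambda$ are odd.
Then $Y_S$ does not depend on which antipodal pairs $\{x,-x\}$ are contained in $S$.
This is the degeneracy studied in \cite{GM,IM}.
\end{rem}

\section{Density of eigenvalues}

Let $\phi_\varepsilon(z)=(2\pi\varepsilon^2)^{-1}\ee^{-|z|^2/2\varepsilon^2}$, and consider the characteristic function
\[
\varphi(t)=\frac1D\sum_{S\in\Omega^\circ}\ee^{\ii\langle t,X_S\rangle}.
\]

\begin{lemma}\label{lem:decay}
For every $A>1$, $\varphi(t)$ is negligible, uniformly in $L^{0.05}\le|t|\le L^A$ and $p\in[a,b]^N$.
\end{lemma}

The proof is in Appendix \ref{app:decay}.

\begin{prop}\label{prop:local}
Let $p=p(L)\in[a,b]^N$ be deterministic rates whose empirical measure tends to $\nu$.
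For every $A>0$ and $\varepsilon=L^{-A}$,
\[
\sup_{u\in\CC}\Big|\frac1D\sum_{S\in\Omega^\circ}\phi_\varepsilon(X_S-u)-g(u)\Big|\longrightarrow0 .
\]
\end{prop}

\begin{proof}
By Fourier inversion and Lemma \ref{lem:decay}, it suffices to show that $\varphi-\hat g$ tends to zero in $L^1(|t|\le L^{0.05})$, where $\hat g$ is the characteristic function of $g$.

Choose $(I,\zeta)$ uniformly, and let $\zeta_0$ be the $N$-th root of unity with $\arg(\zeta/\zeta_0)\in[0,2\pi/N)$.
It is independent of $I$.
Put $f_j=Z(\zeta_0\omega^j)-Z_0$. The sum of all $L$ numbers $f_j$ is exponentially small.
Applying \eqref{eq:equi} to $\psi Z'(\psi)$ and using the bound on $\tau_S$, we get
\[
Y_S=\sum_{j\in I}f_j+O(\log^2L)\qquad(S\in\Omega^\circ).
\]
Realize $I$ and a set $I'$ of law $\PP_0$ as initial segments of one uniformly random ordering of the sites.
Given its size, their symmetric difference is a uniform subset, and its expected size is $O(\sqrt L)$.
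So the sums of $f_j$ over $I$ and $I'$ differ by $O(L^{1/4})$ in $L^2$.
The sum over $I'$ has bounded independent terms. Thus, for $|t|\le L^{0.05}$,
\[
\varphi(t)=\hat g_L(t)+O\big((1+|t|)L^{-1/4}+|t|^3L^{-1/2}\big).
\]
Here $g_L$ is the centred Gaussian whose covariance is $\frac NL(1-\frac NL)$ times that of $Z$ on $\TT$.
The integral of the error tends to zero, and $\hat g_L\to\hat g$ in $L^1$.
\end{proof}

\section{Degeneracy}

In this section the rates are fixed, and all labels belong to $\Omega^\circ$.
We assume that, for a constant $c_0>0$,
\begin{equation}\label{eq:H}
\text{at least $c_0L$ of the rates are at mutual distances at least $c_0/L$.}
\end{equation}

\subsection{Variation of the rates}

Let $\lambda(z)=P(z)/(zP'(z))$. At $z=Z(\psi)$ this equals $\psi Z'(\psi)/(LZ(\psi))$, so $|\lambda|\asymp1/L$ near the oval.
For a label $S$ put
\[
m_0=\sum_{j\in I}\lambda(z_j),\qquad m=\frac1{m_0}\sum_{j\in I}z_j\lambda(z_j).
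\]
By \eqref{eq:equi}, $m_0=\rho+o(1)$ and $m=o(1)$.

\begin{lemma}\label{lem:grad}
With $\partial_k=\partial/\partial p_k$, we have
\[
m_0\,\partial_k\log w_S=\frac1{p_k}+\sum_{j\in I}\frac{\lambda(z_j)}{p_k-z_j},\qquad
\partial_kY_S=-\frac NL+\frac m{p_k}+\sum_{j\in I}\frac{(m-z_j)\lambda(z_j)}{p_k-z_j}.
\]
\end{lemma}

\begin{proof}
Differentiating $P(z_j)=w_S$ gives $\partial_k\log z_j=\lambda(z_j)\big(\partial_k\log w_S-(p_k-z_j)^{-1}\big)$.
The sum over $j$ is $1/p_k$ by \eqref{eq:bethe}, which is the first formula.
For the second, multiply by $z_j$ before summing.
\end{proof}

Let $J_S$ be the real $4\times N$ Jacobian matrix of $p\mapsto(Y_S,\log w_S)\in\CC^2$.
For a tuple $\bS=(S_1,\dots,S_n)$ and a subspace $W\subset\RR^N$, define
\[
\sigma(\bS)=\min_{v\in(\RR^4)^n,\,|v|=1}\Big|\sum_lv_lJ_{S_l}\Big|,\qquad
\Delta(S,W)=\min_{v\in\RR^4,\,|v|=1}\dist(vJ_S,W).
\]
Thus $\sigma(\bS)$ is the least singular value of the joint Jacobian.
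If $\sigma(\bS)\le\delta$, then some $S_l$ satisfies $\Delta(S_l,W)\le\sqrt n\,\delta$, where $W$ is spanned by the rows of the other Jacobians.

Introduce the vectors
\[
V(I;s,\alpha,\beta)=\Big(\sum_{j\in I}\frac{(\alpha z_j+\beta)\lambda(z_j)}{p_k-z_j}\Big)_{k=1}^N\in\CC^N,\qquad z_j=Z(s\omega^j),
\]
and let $W_0$ be spanned by $(1)_k$ and $(1/p_k)_k$. By Lemma \ref{lem:grad}, for each $v\in\RR^4$ there are $\alpha,\beta\in\CC$ with
\begin{equation}\label{eq:row}
vJ_S\equiv\re V(I;s,\alpha,\beta)\pmod{W_0},\qquad|\alpha|+|\beta|\asymp|v| .
\end{equation}

\subsection{Rational functions with poles near the oval}

\begin{lemma}\label{lem:moments}
Let $\mathcal R(x)=r_0/x+\sum_{i\geq1}r_i/(x-Z(\psi_i))$, where $|\log|\psi_i||\le\tau_0$ and $\sum_{i\geq0}|r_i|\le1$.
Suppose that $|\mathcal R(p_k)|\le\delta$ for all $k$, where $\ee^{-L}\le\delta\le1$.
Then $|r_0|\le C\delta^c$, and every polynomial $f$ of degree at most $K$ satisfies
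\begin{equation}\label{eq:moments}
\Big|\sum_{i\geq1}r_i\psi_i^{-1}f(\psi_i^{-1})\Big|\le C^{K+1}\delta^c\max_\TT|f| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the closed region bounded by $Z(\kappa^2\TT)$. It contains $[0,b]$.
The function $x\mathcal R(x)$ is holomorphic and bounded by $C$ within a fixed distance $c_1$ of $\mathcal D$.

By \eqref{eq:H}, some interval of length $c_1/10$ contains $cL$ rates at mutual distances at least $c_0/L$.
For $1\le n\le cL$, we can therefore select $n$ of them at mutual distances at least $c/n$.
Interpolate $x\mathcal R(x)$ at these points, and consider a disc of radius $c_1/10$ about one of them.
On this disc, Lagrange's formula bounds the interpolating polynomial by $C^n\delta$, and Hermite's formula bounds the remainder by $C4^{-n}$.
Taking $n$ to be a small multiple of $\log(1/\delta)$ gives $|x\mathcal R(x)|\le C\delta^c$ on the disc.
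The three circles theorem, applied along chains of boundedly many discs, extends this bound to $\mathcal D$, with new constants.

Setting $x=0$ gives the bound on $r_0$.
By the residue theorem in the exterior of $\mathcal D$, the sum in \eqref{eq:moments} equals
\[
-\frac1{2\pi\ii}\oint_{\partial\mathcal D}\mathcal R(x)\,\psi(x)^{-1}f(\psi(x)^{-1})\,dx .
\]
On this contour $|f(\psi^{-1})|\le\kappa^{-2K}\max_\TT|f|$.
\end{proof}

The next lemma is the main tool.
It says that a short arc free of poles prevents $\mathcal R$ from being exponentially small at the rates.

\begin{lemma}\label{lem:gap}
Let $M\le L$ be sufficiently large, and let $(\ell,G,\ell')$ be one of the triples
\[
\textup{(i)}\ \ (M^{0.6},M^{0.8},M^{0.91}),\qquad\textup{(ii)}\ \ (M^{0.95},M^{0.99},M^{0.985}).
\]
Let $\mathcal R(x)=\sum_ir_i/(x-Z(\psi_i))$ be a nonempty sum with the following properties.
\begin{itemize}
\item $\ee^{-\ell}\le|r_i|\le1$, $|\log|\psi_i||\le M^{-0.45}$, and $|\psi_i-\psi_{i'}|\geq\ee^{-\ell}$ for $i\neq i'$.
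\item Every arc of length $1/M$ contains at most four of the arguments $\arg\psi_i$.
\item Some arc of length $G/M$ contains none of them.
\end{itemize}
Then $\max_k|\mathcal R(p_k)|>\ee^{-\ell'}$.
\end{lemma}

\begin{proof}
Put $\eta=G/(2M)$ and $\varepsilon=\ell/M$. Then $M^{-0.45}=o(\varepsilon)$, $\varepsilon=o(\eta)$ and $\eta=o(1)$ as $M\to\infty$.
Let $\psi_1$ be a first point after the empty arc, in the counterclockwise direction.
Write $\psi=\ee^{\ii(\theta+\theta_*)}$, and choose the real constant $\theta_*$ so that $\re\theta_1=\eta-\varepsilon$.
Every other point is then either \emph{near}, meaning $|\re\theta_i-\eta|\le\varepsilon$, or \emph{far}, meaning $\eta+\varepsilon\le|\re\theta_i|\le\pi$.

We construct a test function that vanishes at the near points and is much larger at $\psi_1$ than at the far points.
Let
\[
f_1(\psi)=\prod_{i\text{ near}}(\psi^{-1}-\psi_i^{-1}).
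\]
There are $O(\ell)$ near points, and all but three of them are at distance at least $c/M$ from $\psi_1$.
Hence $|f_1(\psi_1)|\geq\ee^{-C\ell\log M}$. Also $|f_1|\le C^\ell$ on $\TT$ and at all $\psi_i$.

Next, let $\mathsf T_{2K}$ be the Chebyshev polynomial, and put
\[
f_2(\psi)=\psi^{-K}\,\mathsf T_{2K}(y),\qquad y=\frac{\cos(\theta/2)}{\cos(\eta/2)} .
\]
This is a polynomial in $\psi^{-1}$ of degree $2K$, bounded by $C^K$ on $\TT$.
Let $\mathfrak g(\theta)=\log|y+\sqrt{y^2-1}|\geq0$ be the Green function of $[-1,1]$, evaluated at $y$. Then
\[
\sinh(2K\mathfrak g)\le|\mathsf T_{2K}(y)|\le\ee^{2K\mathfrak g}.
\]
For real $\theta$, we have $\mathfrak g(\theta)=0$ when $\eta\le|\theta|\le\pi$, and $\mathfrak g(\eta-\varepsilon)\geq c\sqrt{\varepsilon\eta}$.
Consider the vertical segment from $\re\theta_i$ to $\theta_i$, for $i=1$ or $i$ far. Along it,
\[
|\nabla\mathfrak g|=\frac{|\sin(\theta/2)|}{2\,\big|\sin\frac{\eta-\theta}2\,\sin\frac{\eta+\theta}2\big|^{1/2}}\le C\sqrt{\eta/\varepsilon}.
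\]
The segment has length $o(\varepsilon)$, so $\mathfrak g$ changes by $o(\sqrt{\varepsilon\eta})$.
Since also $|\psi_i|^{-K}=\ee^{o(K\varepsilon)}$, we obtain, when $K\sqrt{\varepsilon\eta}$ is large,
\[
|f_2(\psi_1)|\geq\ee^{cK\sqrt{\varepsilon\eta}},\qquad|f_2(\psi_i)|\le\ee^{o(K\sqrt{\varepsilon\eta})}\quad(i\text{ far}).
\]

Take $K=\lceil C_1\ell\log M/\sqrt{\varepsilon\eta}\,\rceil$ with $C_1$ a large constant.
There are $O(M)$ far points, so the term $i=1$ dominates, and
\[
\Big|\sum_ir_i\psi_i^{-1}f_1(\psi_i)f_2(\psi_i)\Big|\geq1 .
\]
Suppose that $|\mathcal R(p_k)|\le\ee^{-\ell'}$ for all $k$.
Lemma \ref{lem:moments}, applied to $\mathcal R/(CM)$, then gives $1\le MC^{K}\ee^{-c\ell'}$.
This is impossible, since $K\asymp M\sqrt{\ell/G}\,\log M=o(\ell')$ in both cases.
\end{proof}

\subsection{Counting nearly degenerate labels}

We use four scales $\delta_0\gg\delta_1\gg\delta_2\gg\delta_3$, all of size $D^{-o(1)}$:
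\[
\delta_0=\ee^{-L^{0.5}},\qquad\delta_1=\ee^{-L^{0.92}},\qquad\delta_2=\ee^{-L^{0.94}},\qquad\delta_3=\ee^{-L^{0.99}}.
\]
Put
\[
\iota(S)=\dist(\im\log w_S,\pi\ZZ),\qquad\sep(S,S')=\big|\log|w_S/w_{S'}|\big| .
\]
The grid $\{s\omega^j\}_j$ of $S$ is at distance at least $c\,\iota(S)/L$ from its complex conjugate.
It is at distance at least $c\sep(S,S')/L$ from the grid of $S'$ and from the conjugate of that grid.
We call $S'\neq S$ a \emph{twin} of $S$ if $|\nabla Y_S-\nabla Y_{S'}|\le\delta_3$ in $\CC^N$.

\begin{prop}\label{prop:count}
Fix $A$, $d$ and $n\geq2$, and let $\dim W\le d$. The following hold for large $L$.
\begin{enumerate}
\item[(a)] If $\delta_3\le\delta\le L^{-2}$, then at most $\delta^AD$ labels satisfy $\Delta(S,W)\le\delta$.
\item[(b)] At most $\delta_1^{-C}$ labels satisfy $\Delta(S,W)\le4\delta_1$ and $\iota(S)\geq\delta_0/2$.
\item[(c)] At most $\delta_3^{-C}D^{n-2}$ tuples $\bS=(S_1,\dots,S_n)$ satisfy $\sigma(\bS)\le2\delta_3$ and
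\[
\iota(S_l)\geq\delta_0/2,\qquad\sigma(S_l)\geq\delta_1/2,\qquad\sep(S_l,S_{l'})\geq\delta_2/2\qquad\text{for all }l\neq l'.
\]
\item[(d)] At most $\ee^{-L^{0.93}}D$ labels have a twin.
\end{enumerate}
\end{prop}

\begin{proof}
We begin with a reduction used in all four parts.
Suppose $\Delta(S,W)\le\delta$, and fix a representation $(I,\zeta)$ of $S$.
By \eqref{eq:row}, some vector $\re V(I;s,\alpha,\beta)$ with $|\alpha|+|\beta|\asymp1$ is within $\delta$ of $W+W_0$.
This vector is bounded by $L^C$ and is $L^C$-Lipschitz in $(s,\alpha,\beta)$.
Sort such labels into $(L/\delta)^C$ \emph{classes} according to
\begin{itemize}
\item the value of $\zeta$,
\item the value of $(s,\alpha,\beta)$, up to $\delta L^{-C}$, and
\item the projection of the vector to $W+W_0$, up to $\delta$.
\end{itemize}
In each class, use the parameters $(s,\alpha,\beta)$ of one fixed member, and put $z_j=Z(s\omega^j)$ and $r_j=(\alpha z_j+\beta)\lambda(z_j)$.
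If the sets $I$ and $I'$ occur in the class, then
\begin{equation}\label{eq:diff}
\mathcal R(x)=\sum_j\big(\mathbf 1_I(j)-\mathbf 1_{I'}(j)\big)\Big(\frac{r_j}{x-z_j}+\frac{\bar r_j}{x-\bar z_j}\Big)
\quad\text{satisfies}\quad\max_k|\mathcal R(p_k)|\le C\delta .
\end{equation}

(a) Let $M=\min\{L,\lceil(\log1/\delta)^{1.05}\rceil\}$.
There is an arc of arguments of length $c$ inside $[\pi/4,3\pi/4]$ on which $|r_j|\asymp1/L$.
Select $cM$ sites in this arc, at mutual angular distances greater than $1/M$.
Suppose that $I\neq I'$ lie in one class and differ only at the selected sites.
Then Lemma \ref{lem:gap}(i) applies to $cL\mathcal R$, and gives $CL\delta>\ee^{-M^{0.91}}$.
This is false, because $L\delta\le\delta^{1/2}$ and $M^{0.91}=o(\log1/\delta)$.

So, within a class, $I$ is determined by its restriction to the unselected sites.
The class therefore has $\PP_0$-probability at most $\ee^{-cM}$.
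By \eqref{eq:bern}, the total proportion of labels is at most $(L/\delta)^C\ee^{-cM}$.
This proves (a), since $M/\log(1/\delta)\to\infty$ uniformly in the stated range.

(b) The points $z_j$ are at mutual distances at least $c/L$.
Hence at most one site has $|\alpha z_j+\beta|<L^{-2}(|\alpha|+|\beta|)$.
Prescribe $I$ at that site and at all sites with $|\arg(s\omega^j)|\le L^{-0.2}$. There are at most $2^{CL^{0.8}}$ ways to do so.
Suppose that $I\neq I'$ lie in one class and have the same prescription.
The lower bound on $\iota$ separates the two grids in \eqref{eq:diff}, so Lemma \ref{lem:gap}(i) applies with $M=L$.
It gives $C\delta_1>\ee^{-L^{0.91}}$, which is false.
The number of labels is thus at most $(L/\delta_1)^C2^{CL^{0.8}}$.

(c) Take a unit vector $v$ with $|\sum_lv_lJ_{S_l}|\le2\delta_3$. After reordering, $|v_1|\geq n^{-1/2}$.
Since $\sigma(S_1)\geq\delta_1/2$, another component, say $v_2$, has $|v_2|\geq\delta_1L^{-C}$.
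Fix $S_3,\dots,S_n$, and let $W$ be spanned by the rows of their Jacobians.
Then $v_1J_{S_1}+v_2J_{S_2}$ is within $2\delta_3$ of $W$.

Sort the pairs $(S_1,S_2)$ into $\delta_3^{-C}$ classes as above.
Prescribe both sets as in (b), now on the arc $|\arg\psi|\le L^{-0.01}$.
Two different pairs with the same class and prescription give a function like \eqref{eq:diff}, with poles on four grids.
These grids are at mutual distances at least $c\delta_2/L$, and the nonzero residues are at least $\delta_1L^{-C}$ in modulus.
Lemma \ref{lem:gap}(ii) gives $C\delta_3>\ee^{-L^{0.985}}$, which is false.
So there are at most $\delta_3^{-C}$ pairs for each choice of $S_3,\dots,S_n$.

(d) Let $S'$ be a twin of $S$, and mark its data by primes. By Lemma \ref{lem:grad},
\begin{equation}\label{eq:twin}
\big|(m-m')(1/p_k)_k+V(I;s,-1,m)-V(I';s',-1,m')\big|\le\delta_3 .
\end{equation}
If $|w_S/w_{S'}-1|\geq\delta_2$, the two grids are at distance at least $c\delta_2/L$.
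The argument of (c) then applies to the complex relation \eqref{eq:twin}, in which no conjugate grids occur.
It shows that there are at most $\delta_3^{-C}$ such pairs.

Now suppose $|w_S/w_{S'}-1|<\delta_2$.
Choose the representation of $S'$ so that $|s-s'|\le C\delta_2/L$.
Lemma \ref{lem:moments} applied to \eqref{eq:twin} gives $|m-m'|\le C\delta_3^c$.
Hence the sequence $y=\mathbf 1_I-\mathbf 1_{I'}\in\{0,\pm1\}^L$ satisfies
\begin{equation}\label{eq:y}
\Big|\sum_jy_j\frac{(m-z_j)\lambda(z_j)}{p_k-z_j}\Big|\le C\delta_2\quad\text{for all }k,\qquad|(m-z_j)\lambda(z_j)|\asymp\frac1L .
\end{equation}

We make three observations about $y$.
First, $y\neq0$. Indeed, if $I=I'$, then \eqref{eq:tau} gives $\tau_S-\tau_{S'}=O(\delta_2)$, so $\zeta-\zeta'=O(\delta_2)$.
Both numbers are $NL$-th roots of $\xi^L$, so they are equal, and $S=S'$.

Second, the support of $y$ is large. Let its size be $K$, and apply \eqref{eq:moments} to the monic polynomial that vanishes at all but one of the corresponding points $(s\omega^j)^{-1}$.
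We get $(c/L)^K\le C^K\delta_2^c$, so $K\geq cL^{0.94}/\log L$.

Third, at most $\delta_1^{-C}$ sequences $y$ occur.
Indeed, sort them by the value of $(s,m)$ up to $\delta_1L^{-C}$ and by their values at $\lceil L^{0.8}\rceil$ fixed consecutive sites.
By \eqref{eq:y} and Lemma \ref{lem:gap}(i), these data determine $y$.

Each $y$ determines $\mathbf 1_I$ on the support of $y$.
By \eqref{eq:bern}, the proportion of labels $S$ in this case is therefore at most $\delta_1^{-C}\exp(-cL^{0.94}/\log L)$.
Together with the first case, this proves (d).
\end{proof}

Part (a) implies that, for fixed $n\geq1$ and $A$, and large $L$,
\begin{equation}\label{eq:rare}
\#\{\bS\in(\Omega^\circ)^n\,;\,\sigma(\bS)\le3\delta\}\le\delta^AD^n\qquad(\delta_3\le\delta\le L^{-3}).
\end{equation}

\section{Poisson statistics}

Theorem \ref{thm:main} will follow from a statement that uses much less randomness.

\begin{thm}\label{thm:smooth}
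Assume \eqref{eq:weak}.
Let $p^0=p^0(L)\in[a,b]^N$ be deterministic rates that satisfy \eqref{eq:H} and whose empirical measure tends to a measure $\nu$.
Fix $A_0\geq2$, and let $p_k=p_k^0+L^{-A_0}U_k$, where the $U_k$ are independent with a common smooth density supported in $[-1,1]$.
Then \eqref{eq:main} holds.
\end{thm}

Let $Q=p^0+[-L^{-A_0},L^{-A_0}]^N$.
Every $p\in Q$ satisfies \eqref{eq:H} with $c_0/2$, and Proposition \ref{prop:local} holds uniformly on $Q$.

\subsection{Averaging over the rates}

\begin{lemma}\label{lem:density}
Fix $d$. There is a measure $\mathfrak m$ on $Q$, of total mass at most $L^C$, with the following property.
Let $\Phi:[a,b]^N\to\RR^d$ have partial derivatives of size $O(L)$ in each fixed order.
Let $0<\delta<1$, and let $B\subset Q$ be a Borel set on which the least singular value of the Jacobian of $\Phi$ is at least $\delta$.
Let $B^+$ be the $\delta L^{-5}$-neighbourhood of $B$ in the supremum norm.
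Then there is a function $\chi$ with $\mathbf 1_B\le\chi\le\mathbf 1_{B^+}$ such that the image of $\chi\,d\PP$ under $\Phi$ has a density $q$ with
\[
|q|+|\nabla q|\le(L/\delta)^C\,\mathfrak m(B^+).
\]
\end{lemma}

The proof, by integration by parts, is in Appendix \ref{app:density}.
We apply the lemma to families $(\Phi_\bS,B_\bS)$ indexed by tuples.
Suppose that every point of $Q$ lies in at most $M$ of the sets $B_\bS^+$, and that $\mathcal T\subset\RR^d$ has volume $|\mathcal T|$. Summing over $\bS$ gives
\begin{equation}\label{eq:crude}
\EE\,\#\{\bS\,;\,p\in B_\bS,\ \Phi_\bS(p)\in\mathcal T\}\le(L/\delta)^CM|\mathcal T| .
\end{equation}
Between $B$ and $B^+$, the functions $\sigma$, $\iota$ and $\sep$ change by $o(\delta)$.
The numerical factors in Proposition \ref{prop:count} and \eqref{eq:rare} leave room for this.

By approximation in total variation, we may assume that $\mu$ has a bounded density with compact support.
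Let $u_1,u_2$ be independent of each other and of $p$, with law $\mu$.
From now on, $\PP$ and $\EE$ refer to $(p,u_1,u_2)$.

Put $h=D^{-1/2}$ and fix a constant $C_0$.
The \emph{windows} are the two discs $|X-u_i|\le C_0h$. We say that $S$ lies in a window if $X_S$ does.
For fixed $p$ and $S$, this has probability $O(h^2)$.
For fixed $u_1,u_2$, an $n$-tuple in the windows has $(Y_{S_1},\dots,Y_{S_n})$ in a set of volume $O(L^nD^{-n})$.

Let $\Omega^*=\{S\in\Omega^\circ\,;\,\iota(S)\geq\delta_0\}$, a set that depends on $p$.
We apply \eqref{eq:rare} to the labels with $\sigma(S)<L^{-3}$, and \eqref{eq:crude} with $\Phi=\im\log w_S$ to the others.
Since $\im\log w_S=O(L)$, this gives
\begin{equation}\label{eq:real}
\EE\,\#(\Omega\setminus\Omega^*)=o(D).
\end{equation}

\subsection{Removing the degenerate tuples}

Fix $n$. Let $\mathcal N$ be the number of labels of $\Omega^*$ in the windows.
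Let $\mathcal E$ be the event that the windows contain a tuple of at most $n$ distinct labels of $\Omega^*$ with $\sigma<\delta_3$.

\begin{lemma}\label{lem:bad}
We have $\EE\,\mathcal N^{2n}\le\delta_1^{-C}$ and $\PP(\mathcal E)\le C\ee^{-L^{0.93}}$.
Consequently, $\EE[\mathcal N^n\mathbf 1_{\mathcal E}]\to0$.
\end{lemma}

\begin{proof}
Go through the entries of a $2n$-tuple counted by $\mathcal N^{2n}$ in order.
Keep an entry $S$ if $\Delta(S,W)\geq\delta_1$, where $W$ is spanned by the Jacobian rows of the entries already kept.
By back substitution, the kept subtuple has $\sigma\geq(\delta_1/L)^C$.
By \eqref{eq:crude}, the expected number of such subtuples in the windows is at most $\delta_1^{-C}$.
Given the subtuple, each discarded entry has at most $\delta_1^{-C}$ possible values, by Proposition \ref{prop:count}(b).
This proves the first bound.

For the second bound, we distinguish three cases. All labels below belong to $\Omega^*$.

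\emph{Case 1: a label in a window has a twin or has $\sigma(S)<\delta_1$.}
For every $p$, there are at most $2\ee^{-L^{0.93}}D$ such labels, by Proposition \ref{prop:count}(b) and (d).
Averaging over $u_1,u_2$ bounds the probability by $C\ee^{-L^{0.93}}$.

\emph{Case 2: Case 1 fails, and two labels $S\neq S'$ in the windows have $\sep(S,S')<\delta_2$.}
For pairs with $\sigma(S,S')\geq\delta_1$, apply \eqref{eq:crude} to $\Phi=(Y_S,Y_{S'},\log|w_S/w_{S'}|)\in\RR^5$.
Their expected number is at most $\delta_1^{-C}\delta_2$.

By Proposition \ref{prop:count}(b), at most $\delta_1^{-C}D$ pairs have $\sigma(S,S')<2\delta_1$.
The probability that one of them has a member in each window is at most $\delta_1^{-C}Dh^4=D^{-1+o(1)}$.
If both members lie in the same window, then $|Y_S-Y_{S'}|\le C\sqrt L\,h$.
They are not twins, so the real or the imaginary part of $Y_S-Y_{S'}$ has a gradient of norm at least $\delta_3/2$.
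Apply \eqref{eq:crude} to this part.
The expected number of non-twin pairs with $\sigma(S,S')<\delta_1$ and $|Y_S-Y_{S'}|\le C\sqrt L\,h$ is at most $\delta_3^{-C}Dh$.
Averaging over $u_1,u_2$ gives a further factor $O(h^2)$, so these pairs contribute $D^{-1/2+o(1)}$.

\emph{Case 3: $\mathcal E$ occurs, and Cases 1 and 2 fail.}
Take a minimal tuple $(S_1,\dots,S_l)$ of distinct labels in the windows with $\sigma<\delta_3$.
Then $2\le l\le n$ and $\sigma(S_1,\dots,S_{l-1})\geq\delta_3$, and the tuple is of the kind counted in Proposition \ref{prop:count}(c).
Apply \eqref{eq:crude} with $\Phi=(Y_{S_1},\dots,Y_{S_{l-1}})$ and $M=\delta_3^{-C}D^{l-2}$.
The expected number of such tuples is at most $\delta_3^{-C}D^{l-2}D^{-(l-1)}=D^{-1+o(1)}$.

The three cases give the second bound. The last assertion follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Correlation functions}

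\begin{prop}\label{prop:corr}
Let $f_1,\dots,f_n$ be continuous functions on $\CC$ with compact support.
Let each of $\tilde u_1,\dots,\tilde u_n$ stand for $u_1$ or $u_2$, and put
\[
f_\bS=\prod_{l=1}^nf_l\big(\sqrt{Dg(\tilde u_l)}\,(X_{S_l}-\tilde u_l)\big).
\]
Then, with the sum taken over $n$-tuples of distinct labels of $\Omega^*$,
\[
\EE\Big[\sum_\bS f_\bS\;\Big|\;u_1,u_2\Big]\longrightarrow\prod_{l=1}^n\int_\CC f_l\qquad\text{in }L^1(\mu\otimes\mu).
\]
\end{prop}

\begin{proof}
Choose $C_0$ so that $f_\bS=0$ unless $\bS$ lies in the windows.
Let $\chi_\bS$ be given by Lemma \ref{lem:density} for $\Phi=(Y_{S_1},\dots,Y_{S_n})$ and $B=\{\sigma(\bS)\geq L^{-3}\}$.
It vanishes where $\sigma(\bS)<L^{-3}/2$, and in particular when $\bS$ has a repeated entry.

We first replace the sum by $\sum_{\bS\in(\Omega^\circ)^n}\chi_\bS f_\bS$.
The difference comes from three kinds of tuples in the windows. The expected number of each kind tends to zero.
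\begin{itemize}
\item Tuples of distinct labels of $\Omega^*$ with $\sigma<\delta_3$ are covered by Lemma \ref{lem:bad}.
\item Tuples with $\delta_3\le\sigma<L^{-3}$ are split into dyadic ranges $\delta\le\sigma<2\delta$.
By \eqref{eq:rare} and \eqref{eq:crude}, each range contributes at most $(L/\delta)^C\delta^A$, where $C$ does not depend on $A$.
\item For tuples with $\sigma\geq L^{-3}$ and some $S_l\notin\Omega^*$, add the coordinate $\im\log w_{S_l}$ to $\Phi$.
Then \eqref{eq:crude} gives the bound $L^C\delta_0$.
\end{itemize}

Let $q_\bS$ be the density of $(X_{S_1},\dots,X_{S_n})$ under $\chi_\bS\,d\PP$, and let $q=D^{-n}\sum_\bS q_\bS$.
By Lemma \ref{lem:density}, $|\nabla q|\le L^{C_1}$ for some $C_1$.
As $h$ is exponentially small,
\[
\EE\Big[\sum_\bS\chi_\bS f_\bS\;\Big|\;u_1,u_2\Big]=q(\tilde u)\prod_{l=1}^n\frac{\int f_l}{g(\tilde u_l)}+o(1),\qquad\tilde u=(\tilde u_1,\dots,\tilde u_n).
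\]
The same gradient bound lets us compute $q(\tilde u)$ at the polynomial scale $\varepsilon=L^{-C_1-1}$:
\[
q(\tilde u)=\EE\Big[D^{-n}\sum_\bS\chi_\bS\prod_l\phi_\varepsilon(X_{S_l}-\tilde u_l)\;\Big|\;u_1,u_2\Big]+o(1).
\]
By \eqref{eq:rare}, $\chi_\bS=1$ for all but a negligible proportion of tuples. Since $\phi_\varepsilon\le\varepsilon^{-2}$, we may drop $\chi_\bS$.
The sum then factorizes, and Proposition \ref{prop:local} gives $q(\tilde u)=\prod_lg(\tilde u_l)+o(1)$, uniformly in $\tilde u$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Define $\Xi_u^*$ as in \eqref{eq:Xi}, using the points $X_S$ with $S\in\Omega^*$.
Restrict to the event that the two windows are disjoint, whose probability tends to one.
Proposition \ref{prop:corr} then says that the joint factorial moments of $(\Xi_{u_1}^*,\Xi_{u_2}^*)$ converge to those of two independent copies of $\Pi$.
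By the method of moments, the pair converges in law to two such copies.
With $F_0=F-\EE F(\Pi)$, it follows that
\[
\EE\Big(\int F_0(\Xi_u^*)\,\mu(du)\Big)^2=\EE\big[F_0(\Xi_{u_1}^*)F_0(\Xi_{u_2}^*)\big]\longrightarrow0 .
\]

It remains to compare $\Xi_u^*$ with $\Xi_u$.
Suppose that $S$ has no twin at $p^0$.
Then, for every other $S'\in\Omega^\circ$, the real analytic function $Y_S-Y_{S'}$ is nonconstant on $Q$, and so is almost surely nonzero.
By Proposition \ref{prop:count}(d) and Lemma \ref{lem:bethe}, the labels therefore give $D-o(D)$ distinct eigenvalues, almost surely.
The matrix has size $D$. Together with \eqref{eq:real}, this shows that the multisets $\{X_i\}_{i\le D}$ and $\{X_S\}_{S\in\Omega^*}$ differ in $o(D)$ points on average.
The set of $u$ within $C_0h$ of one of these points has expected $\mu$-measure $o(D)h^2=o(1)$.
So $\Xi_u$ and $\Xi_u^*$ agree on any fixed disc with probability tending to one, and the preceding limits hold for $\Xi_u$ as well.
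\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $p_1^0,p_2^0,\dots$ be independent with law $\nu$.
Divide $[a,b]$ into cells of length $1/L$.
The density of $\nu$ is bounded, so the expected number of cells occupied by $p_1^0,\dots,p_N^0$ is at least $cL$.
By the bounded differences inequality and the Borel--Cantelli lemma, \eqref{eq:H} holds almost surely for all large $L$.
The empirical measure tends to $\nu$ almost surely.
Conditioning on $p^0$ and applying Theorem \ref{thm:smooth}, we obtain \eqref{eq:main} for the rates $p_k^0+L^{-2}U_k$.
Since the density has bounded variation, the law of these rates is within $O(NL^{-2})=o(1)$ of $\nu^{\otimes N}$ in total variation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spacing}]
Let $G$ be a continuous function on $[0,\infty]\times\{|z|\le1\}$ with values in $[0,1]$.
Let $f\geq0$ be continuous with compact support and $\int f=1$.
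For a configuration $\Xi$, put $F(\Xi)=\sum_{y\in\Xi}f(y)G(\mathfrak s(y),\mathfrak r(y))$, where $\mathfrak s(y)$ and $\mathfrak r(y)$ are the spacing and the spacing ratio at $y$.
This nonnegative function is continuous at almost every realization of $\Pi$.
By the Mecke formula, $\EE F(\Pi)=\EE G(\mathfrak s,\mathfrak r)$, where $(\mathfrak s,\mathfrak r)$ belongs to the origin in $\Pi+\delta_0$.

For a fixed disc $\mathcal K$, the continuity and positivity of $g$ give
\[
\int_{\mathcal K}F(\Xi_u)g(u)\,du\le\frac1D\sum_iG(\mathfrak s_i,\mathfrak r_i)+o(1).
\]
Apply Theorem \ref{thm:main} and the continuous mapping theorem to truncations of $F$, and then let $\mathcal K$ increase to $\CC$.
We obtain $\frac1D\sum_iG(\mathfrak s_i,\mathfrak r_i)\geq\EE G(\mathfrak s,\mathfrak r)-o(1)$ in probability.
The same bound for $1-G$ gives convergence.
Finally, $\PP(\mathfrak s>s)=\ee^{-\pi s^2}$.
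Given the second nearest point of $\Pi$ to the origin, the nearest one is uniform in the centred disc through it, so $\mathfrak r$ is uniform in the unit disc.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:decay}}\label{app:decay}

Put $T=t/\sqrt L$, so that $\langle t,X_S\rangle=\langle T,Y_S\rangle$ and $L^{-0.45}\le|T|\le L^A$.
We find many independent changes of the label, each of which moves this phase by about $L^{-0.45}$.

\subsection{Switches}
Let $n=\lceil A\rceil+2$. Choose an integer $1\le d\le2^{-n-2}L$ such that $v=(d/L)^n$ satisfies $|T|v\asymp L^{-0.45}$.
This is possible because $v$ ranges from $L^{-n}$ to a positive constant, with consecutive ratios at most $2^n$.

Define the Thue--Morse signs $\epsilon_i=\pm1$ by $\prod_{l=0}^{n-1}(1-x^{2^l})=\sum_{0\le i<2^n}\epsilon_ix^i$.
They satisfy $\sum\epsilon_i=\sum i\epsilon_i=0$.
Put $\mathsf Df(\psi)=\sum_i\epsilon_if(\psi\omega^{di})$.
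This is a difference of order $n$, so $\mathsf DZ$, $\mathsf D\Lambda$ and their derivatives are $O(v)$ for $\kappa\le|\psi|\le\kappa^{-1}$.

The first Fourier coefficient of $\theta\mapsto\langle T,\mathsf DZ(\ee^{\ii\theta})\rangle$ is
\[
\tfrac12(\bar TR+TZ_1)\prod_{l=0}^{n-1}(1-\omega^{2^ld}).
\]
Its modulus is at least $c|T|v$, since $|Z_1|\le\kappa^6R$.
The derivative of this function is $O(|T|v)$. Hence there is an arc of length $c$ on which $|\langle T,\mathsf DZ\rangle|\asymp L^{-0.45}$.

Choose $(I,\zeta)$ uniformly.
Given $\zeta$, select greedily $cL$ disjoint blocks $\{j+di\,;\,0\le i<2^n\}$ with $\zeta\omega^j$ in this arc.
Call a block \emph{active} if $I$ meets it exactly in the sites with $\epsilon_i=y_j$, for one of the two signs $y_j$.
By \eqref{eq:bern}, at least $cL$ blocks are active, except with negligible probability.

Condition on $\zeta$, on the set of active blocks, and on $I$ outside them.
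Changing a sign $y_j$ preserves both $\#I$ and $\prod_{i\in I}\omega^i$.
Therefore the signs are conditionally independent and uniform.

\subsection{The nonlinear term}
Consider pairs $H=(H_1,H_2)$ of bounded holomorphic functions on $|\tau|<\tau_0$, with the supremum norm.
For $\|H\|<N\tau_0/4$, let $\tau(H)$ be the unique zero of $N\tau+H_2(\tau)$, and put
\[
\mathcal Q(H)=H_1(\tau(H))-H_1(0).
\]
The function $\mathcal Q$ is holomorphic on this ball, and $|\mathcal Q(H)|\le C\|H\|^2/L$.
For $\|H\|=o(L)$, Cauchy's estimates give
\begin{equation}\label{eq:Q}
\|\mathcal Q'(H)\|\le C\|H\|/L,\qquad\|\mathcal Q^{(l)}(H)\|\le C_lL^{1-l}\quad(l\geq2).
\end{equation}

Now take $H(\tau)=\sum_{x\in S}(Z-Z_0,\Lambda)(\ee^\tau x)$.
For $S\in\Omega^\circ$ we have $Y_S=H_1(0)+\mathcal Q(H)$.
Write $H=H^0+H^1$, where $H^0$ is the conditional expectation and
\[
H^1(\tau)=\frac12\sum_{j\text{ active}}y_j\,(\mathsf DZ,\mathsf D\Lambda)(\ee^\tau\zeta\omega^j).
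\]
Except with negligible probability,
\begin{equation}\label{eq:sizes}
\|H^0\|\le C\sqrt L\log L,\qquad\|H^1\|\le v\sqrt L\log L .
\end{equation}
The first bound follows from \eqref{eq:equi} and $\|H\|\le CL$ whenever $\Omega^\circ$ has conditional probability at least $1-1/L$. By Markov's inequality, this fails with negligible probability.
The second follows from Hoeffding's inequality on a grid of values of $\tau$ of mesh $1/L$.

For $0\le\vartheta\le1$, let $\Theta(\vartheta)=\exp\big(\ii\langle T,\mathcal Q(H^0+\vartheta H^1)\rangle\big)$.
By \eqref{eq:Q}, \eqref{eq:sizes} and $|T|v\asymp L^{-0.45}$, the $l$-th derivative of the exponent is $O(L^{-l/5})$ for each $l\geq1$.
The same bound then holds for $\Theta^{(l)}$.
Fix $K$ and expand at $\vartheta=0$.
Up to an error $O(L^{-K/5})$, we can replace $\Theta(1)$ by a polynomial of degree less than $K$ in the signs $y_j$.
The absolute values of its coefficients sum to at most $L^{C_K}$, so the exceptional events still contribute a negligible amount.

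Each monomial involves fewer than $K$ signs.
Multiply it by $\ee^{\ii\langle T,H_1(0)\rangle}$ and average over the other signs. The result has modulus at most
\[
\prod_j\big|\cos\tfrac12\langle T,\mathsf DZ(\zeta\omega^j)\rangle\big|\le\exp(-cL\cdot L^{-0.9}),
\]
where the product is over those other signs.
Thus $\varphi(t)=O(L^{-K/5})$ for every $K$. \qed

\section{Proof of Lemma \ref{lem:density}}\label{app:density}

Let $\pi(p)$ be the density of the rates, and put $d\mathfrak m=\sum_{|\alpha|\le d+2}|\partial^\alpha\pi|\,dp$.
Since $\pi$ is a product of rescaled smooth densities, $\mathfrak m$ has mass at most $L^C$.

Let $\varepsilon=\delta L^{-5}/3$.
Define $\chi$ by convolving the indicator of the $\varepsilon$-neighbourhood of $B$ with a product of smooth bump densities supported in $[-\varepsilon,\varepsilon]$.
Then $\mathbf 1_B\le\chi\le\mathbf 1_{B^+}$, and the partial derivatives of $\chi$ of order $l$ are $O(\varepsilon^{-l})$.

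On $B^+$, the Jacobian $J$ of $\Phi$ has least singular value at least $\delta/2$.
The columns $V_1,\dots,V_d$ of $J^{\mathsf T}(JJ^{\mathsf T})^{-1}$ are vector fields with $V_i\Phi_l=\delta_{il}$.
Their partial derivatives of each fixed order are at most $(L/\delta)^C$.
Given $t\in\RR^d$ with $|t|\geq1$, choose $i$ with $|t_i|$ maximal, and integrate by parts $d+2$ times along $V_i$.
Together with the trivial bound for $|t|\le1$, this gives
\[
\Big|\int\ee^{\ii t\cdot\Phi}\chi\,\pi\,dp\Big|\le(L/\delta)^C\,\mathfrak m(B^+)\,(1+|t|)^{-d-2}.
\]
Fourier inversion gives the bounds on $q$ and $\nabla q$. \qed

\end{document}
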